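# The distribution of solvable number fields and their norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any finite solvable group and $k$ any number field. We prove an asymptotic formula for the number of $G$-extensions of $k$ of bounded multi-height, provided the height bounds are large compared with the torsion in certain class groups. The leading constant is given by a Brauer group and a Tamagawa measure. The proviso holds unconditionally when the bounds grow quickly along a chief series, and for all polynomially related bounds under the $\ell$-torsion conjecture. In the same range we count the extensions from which given elements are norms, and show that the Hasse norm principle holds for 100% of $G$-extensions exactly when the Bogomolov multiplier of $G$ vanishes. The main new ingredient is cancellation in sums of arithmetic Chern–Simons invariants.

## 1. Introduction

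Let $k$ be a number field and $G$ a finite group. For abelian $G$, Frei, Loughran and Newton [FLN] counted $G$-extensions of $k$ with local conditions, found the leading constant, and deduced how often given elements of $k^*$ are norms. For solvable $G$ such extensions exist by Shafarevich's theorem, and Demeio [Dem] has determined which local conditions they can satisfy. How many are there, and how are they distributed? We answer this for every solvable $G$ and every $k$, in a range of heights which we now describe.

A *$G$-extension* is a continuous surjection $\varphi:\Gamma_k=\mathrm{Gal}(\bar k/k)\to G$. Let $\chi$ be the cyclotomic character. A *type* is an orbit in $G\smallsetminus\{1\}$ under conjugation and the maps $g\mapsto g^{\chi(\gamma)}$, $\gamma\in\Gamma_k$. Let $S_0$ be the set of places dividing $|G|\infty$. A ramified place $v\notin S_0$ has a type, namely that of the image of the generator of tame inertia. Following Gundlach [Gun], let $H_C(\varphi)$ be the product of the norms $q_v$ of the places of type $C$. For $X=(X_C)_C$ put
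$$N(k,G,X)=\#\{G\text{-extensions }\varphi: H_C(\varphi)\le X_C\text{ for all }C\}.$$

From now on $G\ne1$ is solvable. Fix a chief series $G=G_0\supset\dots\supset G_r=1$. Put $Q_i=G/G_i$, and let $\ell_i$ be the exponent of $M_i=G_{i-1}/G_i$.

**Definition 1.1.** Let $X_*=\max_C X_C$ and $Y_i=\max\{X_C: C\subset G_{i-1}\smallsetminus G_i\}$. For $j\le i$, consider the $Q_{j-1}$-extensions whose ramified primes have norms with product at most $\prod_{C\not\subset G_{j-1}}X_C^2$. Each makes $M_j$ a Galois module. Let $h_i$ be the largest order of the resulting groups $\mathrm{Cl}(k(M_j,\mu_{\ell_j}))[\ell_j]$. A sequence of tuples $X$ is *admissible* if $\min_C X_C\to\infty$ and, for all $i$,
$$\log\log Y_i\gg\log\log X_*,\qquad \log h_i=o(\log Y_i).$$

By Minkowski's bound, the last condition holds whenever all ratios $\log Y_{i+1}/\log Y_i$ tend to infinity, however slowly.

Let $b$ be the number of types. For $\xi:\Gamma_v\to G$, put $H_v(\xi)=q_v$ if $v\notin S_0$ and $\xi$ is ramified, and $H_v(\xi)=1$ otherwise. Give $\xi$ the mass $(\zeta_{k,v}(1)^b|G|H_v(\xi))^{-1}$. Let $\tau$ be the product of these measures, multiplied by $(\mathrm{Res}_{s=1}\zeta_k)^b$.

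Let $\mathcal B\subset H^2(G\times\Gamma_k,\bar k^*)$ consist of the classes that vanish on $\Gamma_k$ and, for almost all $v$, on the graph of every $\xi:\Gamma_v\to G$. This is the unramified Brauer group of $BG$ modulo constants. Let $\mathrm{BM}\subset\prod_v\mathrm{Hom}(\Gamma_v,G)$ be its Brauer–Manin set.

**Theorem 1.2.** *Let $k$ be a number field and $G$ a non-trivial finite solvable group. Along any admissible sequence,*
$$N(k,G,X)\sim\mathfrak c_{k,G}\prod_C X_C,\qquad \mathfrak c_{k,G}=\frac{|G|\,|\mathcal B|}{|\mathrm{Hom}(G,k^*)|}\,\tau(\mathrm{BM})>0.$$
*Moreover, the extensions equidistribute in $\mathrm{BM}$: the proportion satisfying given conjugation-invariant conditions at finitely many places tends to the $\tau$-proportion of $\mathrm{BM}$ satisfying them.*

This is Gundlach's form of Malle's conjecture in the admissible range. The constant has the shape predicted by Loughran and Santens [LS1, LS2].

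The $\ell$-torsion conjecture asserts that $|\mathrm{Cl}(K)[\ell]|\ll_{\ell,[K:\mathbb Q],\eta}|\mathrm{disc}\,K|^\eta$ for all $\eta>0$. It says nothing about constants or logarithms, but it is enough to determine both.

**Corollary 1.3.** *Assume the $\ell$-torsion conjecture. Then Theorem 1.2 holds whenever the $\log X_C$ tend to infinity with bounded ratios. For $0<\eta<1/b$, the number of $G$-extensions with $\prod_C H_C\le B$ and all $H_C\ge B^\eta$ is asymptotic to*
$$(1-b\eta)^{b-1}\frac{\mathfrak c_{k,G}}{(b-1)!}B(\log B)^{b-1}.$$

We turn to norms. Let $\mathcal A=\langle\alpha_1,\dots,\alpha_n\rangle\subset k^*$. Among the extensions counted by $N(k,G,X)$, let $N_{\rm loc}(X)$ count those from which every element of $\mathcal A$ is everywhere locally a norm. Let $N_{\rm glob}(X)$ count those from which every element is a global norm.

**Definition 1.4.** For $g,h\in G$, let $m(g,h)$ be the order of $g$ in $\langle g,h\rangle^{\rm ab}$. With the Haar probability measure on $\Gamma_k$, put
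$$\varpi_C=\frac1{|G|}\sum_{g\in C,\,h\in G}\mathrm{vol}\big\{\gamma: hgh^{-1}=g^{\chi(\gamma)},\ \gamma\text{ fixes }k(\mu_m,\sqrt[m]{\mathcal A})\text{ for }m=m(g,h)\big\}.$$
Put $\varpi=\sum_C\varpi_C$ and $\mathcal M=\prod_C X_C(\log X_C)^{\varpi_C-1}$.

We have $0<\varpi_C\le1$, with $\varpi_C=1$ if $\mathcal A=1$. For abelian $G$, the number $\varpi$ is the exponent of [FLN, Def. 1.3].

The *Bogomolov multiplier* $B_0(G)\subset H^3(G,\mathbb Z)$ consists of the classes vanishing on all abelian subgroups generated by two elements.

**Theorem 1.5.** *There are constants $0<\mathfrak c_{\rm glob}\le\mathfrak c_{\rm loc}$ such that, along any admissible sequence,*
$$N_{\rm loc}(X)\sim\mathfrak c_{\rm loc}\mathcal M,\qquad N_{\rm glob}(X)\sim\mathfrak c_{\rm glob}\mathcal M.$$
*Suppose that $\alpha_1,\dots,\alpha_n$ are linearly independent in $k^*/\mu(k)k^{*\ell}$ for all primes $\ell$ dividing $|G|$. Consider the extensions counted by $N_{\rm loc}$ which split completely at $S_0$. The proportion of these counted by $N_{\rm glob}$ tends to $|B_0(G)|^{-n}$.*

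**Theorem 1.6.** *Along any admissible sequence, for 100% of the extensions $K/k$ counted by $N_{\rm loc}$, the group $(k^*\cap N\mathbf A_K^*)/NK^*$ is dual to*
$$\{z\in B_0(G): z\text{ vanishes on the decomposition groups at }S_0\}.$$
*The Hasse norm principle holds for 100% of these extensions if and only if $B_0(G)=0$.*

Gundlach [Gun] proved his conjecture for abelian groups. The cases $S_3$, $D_4$ and $Q_8$ are due to Shankar–Thorne, Hansen–Zanoli and Hansen; see [Han]. For other orderings there are results for families of nilpotent groups [KP], and for many groups whose elements of minimal index generate a proper subgroup [ALWW]. Santens [San] obtains the leading constant over function fields with large constant field.

Harpaz and Wittenberg [HW] proved the existence of extensions with prescribed norms for supersolvable groups. Their example [FLN, Prop. A.9] first showed that the Bogomolov multiplier matters in this problem. Theorem 1.2 is a quantitative form of the theorem of [Dem] for constant groups, and our proof does not use that theorem.

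**Examples 1.7.**

1. Take $k=\mathbb Q$, $G=S_3$ and $\mathcal A=\langle2\rangle$. Let $X_1,X_2$ correspond to transpositions and $3$-cycles. Then $N_{\rm glob}(X)\sim\mathfrak c\,X_1X_2(\log X_1)^{-1/2}(\log X_2)^{-1/3}$ along admissible sequences.
2. Take $k=\mathbb Q$ and $|B_0(G)|=2$. Among the extensions which split at $S_0$ and from which a given prime is everywhere locally a norm, it is a global norm from half. For abelian groups the proportion is 100% [FLN, Thm. 1.9].

**Remark 1.8.** We do not prove Gundlach's conjecture in its full range, nor an upper bound for all $G$-extensions ordered by $\prod_C H_C$. For dihedral groups the full range would imply that $|\mathrm{Cl}(K)[\ell]|$ is bounded on average over quadratic fields. Our proofs use the zero-free half-plane for Dedekind zeta functions from recent preprints; it enters only through Theorem 2.1.

### 1.1. Methodology and structure of the paper

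We remove the layers $M_r,\dots,M_1$ one at a time by Poisson summation, as is done for a single layer in [FLN] and [AO]. Some dual terms do not come from Brauer classes of $BG$. They leave behind arithmetic Chern–Simons invariants, in the sense of Kim [Kim], of the quotient extension. We therefore run the induction on sums twisted by such invariants. We show that a twisted sum cancels unless its $3$-cocycle descends to the next quotient.

To do this we vary three ramified primes. Demeio [Dem] uses a related class in $H^3$ and its triple variation to prove existence, building on Smith [Smi]. Our analysis of the pairs of primes that give no cancellation is modelled on the unlinked indices of Fouvry and Klüners [FK].

In §2 we collect the arithmetic tools, and in §3 we classify $3$-cocycles. Section 4 proves the general counting theorem. In §5 we deduce the results above.

### 1.2. Notation and conventions

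We write $A=\bar k^*$ additively and put $e(x)=\exp(2\pi ix)$. Cochains are continuous, inhomogeneous and normalised. The symbol $\equiv$ means equality up to a coboundary. A homomorphism to a finite group $Q$ is identified with its graph, a map to $Q\times\Gamma_k$.

We fix decomposition groups $\Gamma_v\subset\Gamma_k$ and a compatible system of roots of unity. The latter determines generators $\tau_v$ of tame inertia, and $\sigma_v$ denotes a Frobenius lift. We write $\Gamma_\Sigma$ for the Galois group of the maximal extension unramified outside $\Sigma$, and $N\Sigma$ for the product of the norms of the finite places in $\Sigma$. For archimedean $v$ we put $\zeta_{k,v}=1$.

Implied constants may depend on all fixed data, including the admissible sequence.

## 2. Primes and Galois cohomology

### 2.1. Analytic input

Cureton and Thorner [CT, Thm. 1.1], extending [Ope], prove that $\zeta_K(s)\ne0$ for $\mathrm{Re}\,s>31/32$ and every number field $K$; see also [Liu]. With the effective Chebotarev theorem of Frei, Sofos and Widmer [FSW, Thm. 1.1], this gives the following.

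**Theorem 2.1.** *There is $0<\delta_0<1/2$ with the following property. Let $K/K'$ be a Galois extension of number fields, and let $f$ be a class function on its Galois group with $|f|\le1$ and mean zero. Then*
$$\sum_{N\mathfrak p\le x,\ \mathfrak p\text{ unramified}} f(\mathrm{Frob}_{\mathfrak p})\ll_{[K:\mathbb Q]}x^{1-\delta_0}\log(2|\mathrm{disc}\,K|).$$

We also use the standard bound
$$\sum_{N\mathfrak n\le x}f(\mathfrak n)\ll\frac{x}{\log x}\exp\Big(\sum_{q_v\le x}\frac{f(v)}{q_v}\Big)\qquad(x\ge2)\tag{2.1}$$
for multiplicative $f$ supported on squarefree ideals with $0\le f(v)\ll1$; see [Ten, Ch. III.3].

### 2.2. Simple modules

Let $M$ be a simple $\mathbb F_\ell[\Gamma_k]$-module of bounded order on which $\Gamma_k$ acts through a solvable group. Put $M^*=\mathrm{Hom}(M,A)$, $E=k(M,\mu_\ell)$ and $h=|\mathrm{Cl}(E)[\ell]|$. Let $\Sigma$ be a finite set of places containing those dividing $\ell\infty$ and those ramified in $E$. Call $\Sigma$ *separating* if no non-zero class in $H^1(\Gamma_\Sigma,M)$ or $H^1(\Gamma_\Sigma,M^*)$ is trivial at every place of $\Sigma$.

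**Lemma 2.2.** *The following hold for both $M$ and $M^*$.*

1. *A non-zero class in $H^1(k,M)$ restricts to a surjection $\Gamma_E\to M$. Everywhere locally trivial classes in $H^1(k,M)$ and $H^2(k,M)$ vanish.*
2. *$|H^1(\Gamma_\Sigma,M)|\le(2^{|\Sigma|}h)^{O(1)}$.*
3. *$\Sigma$ becomes separating after adding $O(\log 2h)$ primes of norm at most $(2N\Sigma)^{O(1)}$.*

*Proof.* If $\mathrm{Gal}(k(M)/k)\ne1$, any minimal normal subgroup of it has order prime to $\ell$ and no non-zero fixed vector. As $[E:k(M)]$ is prime to $\ell$, we get $H^1(E/k,M)=0$ in all cases. The image of $\Gamma_E$ under a cocycle is a submodule. Part (1) now follows from Chebotarev's theorem and Poitou–Tate duality.

The classes in $H^1(\Gamma_\Sigma,M)$ that are trivial at $\Sigma$ embed in $\mathrm{Hom}(\mathrm{Cl}(E),M)$, which gives (2). For (3), repeatedly use Theorem 2.1 to find a prime at which a remaining such class is non-trivial. ∎

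Let $v\notin\Sigma$, and let $x,y$ be cocycles on $\Gamma_v$ with values in $M,M^*$. Our roots of unity identify the pairing $\langle\,,\rangle:M\times M^*\to\mu_\ell$ with a pairing $[\,,]$ to $\mathbb Q/\mathbb Z$. We choose its sign so that
$$\mathrm{inv}_v(x\cup y)=\begin{cases}[x(\tau_v),y(\sigma_v)]&\text{if }y\text{ is unramified},\\-[x(\sigma_v),y(\tau_v)]&\text{if }x\text{ is unramified}.\end{cases}\tag{2.2}$$

**Lemma 2.3** (Poisson summation). *Let $W_v:H^1(k_v,M)\to\mathbb C$ be functions which, for almost all $v$, equal the indicator of the unramified classes. Then*
$$\sum_{x\in Z^1(\Gamma_k,M)}\prod_vW_v(x)=\frac{|M|}{|H^0(k,M^*)|}\sum_{y\in H^1(k,M^*)}\prod_v\frac1{|M|}\sum_{x\in Z^1(\Gamma_v,M)}W_v(x)\,e(\mathrm{inv}_v(x\cup y)).$$

*Proof.* By linearity we may take each $W_v$ to be the indicator of a coset of a subgroup. For subgroups this is the Greenberg–Wiles formula [NSW, 8.7.9]. The case of cosets follows from the Poitou–Tate sequence [NSW, 8.6.10]. ∎

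Suppose $\Sigma$ is separating. Fix a complement $V$ to the image of $H^1(\Gamma_\Sigma,M)$ in $\bigoplus_{w\in\Sigma}H^1(k_w,M)$. For $v\notin\Sigma$ split completely in $E$, call $x\in Z^1(\Gamma_{\Sigma\cup\{v\}},M)$ *standard at $v$* if its localisation at $\Sigma$ lies in $V$.

**Lemma 2.4.** *Every $g\in M$ equals $x(\tau_v)$ for some $x$ standard at $v$.*

*Let $\Sigma_1\supset\Sigma$ be finite, and let $y_w\in H^1(k_w,M^*)$ for $w\in\Sigma_1$. There is $y'\in Z^1(\Gamma_{\Sigma_1},M^*)$ such that $y'+y_w$ is unramified at each $w\in\Sigma_1\smallsetminus\Sigma$, and*
$$\sum_{w\in\Sigma_1}\mathrm{inv}_w(x\cup y_w)=[x(\tau_v),y'(\sigma_v)]$$
*whenever $x$ is standard at some $v\notin\Sigma_1$. Both statements hold for any choice of $\Gamma_v$.*

*Proof.* By Poitou–Tate, the obstruction to prescribing the ramification of a class outside $\Sigma$ is dual to a group which vanishes because $\Sigma$ is separating. This gives the first claim, and a cocycle $y'$ with the required ramification.

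The space $V^\perp$ is a complement to the image of $H^1(\Gamma_\Sigma,M^*)$. We may therefore arrange that $(y'+y_w)_{w\in\Sigma}\in V^\perp$. Now apply reciprocity to $x\cup y'$ and use (2.2). ∎

### 2.3. Chern–Simons invariants

Let $f$ be a cochain on a group and $a$ an element of that group. Put $\delta^a=a^{-1}\delta a$ and $f^a(\delta_1,\dots)=af(\delta_1^a,\dots)$. Then
$$f^a-f=dh_af+h_adf,\quad\text{where}\quad (h_af)(\delta_1,\dots)=\sum_j(-1)^jf(\delta_1,\dots,\delta_j,a,\delta_{j+1}^a,\dots).\tag{2.3}$$

Call a cochain on $\Gamma_v$ with values in $A$ *unramified* if it factors through the unramified quotient and its values are units fixed by inertia. An unramified $2$-cocycle is a coboundary.

A *framing* at $v$ of $z\in Z^3(\Gamma_k,A)$ is a cochain $t_v\in C^2(\Gamma_v,A)$ with $dt_v=z|_{\Gamma_v}$. Recall that $H^3(\Gamma_v,A)=H^3(\Gamma_k,A)=0$. Given framings at all places, almost all unramified, choose a global $t$ with $dt=z$ and put
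$$\mathrm{CS}(z,(t_v))=\sum_v\mathrm{inv}_v(t_v-t).$$
By reciprocity this is independent of $t$. It is additive, and it vanishes on $(d\omega,(\omega|_{\Gamma_v}))$.

Suppose $z$ is inflated from $\Gamma_\Sigma$ and has $\Sigma$-unit values. At $v\notin\Sigma$ it has an unramified framing, unique up to coboundaries. By (2.3), the corresponding summand does not depend on the choice of $\Gamma_v$.

## 3. Cocycles of degree three

Let $M$ be a minimal normal subgroup, of exponent $\ell$, of a finite solvable group $Q$. Put $\Delta=Q\times\Gamma_k$ and $\Delta'=\Delta/M$, and let $c\in Z^3(\Delta,A)$. Multilinear forms on $M$ take values in $A$, and *invariant* means $\Delta'$-equivariant. An invariant bilinear form $\lambda$ is determined by $\lambda(g,\cdot)$, or by $\lambda(\cdot,g)$, for any one $g\ne0$. We write $\lambda^t$ for its transpose.

Let $\mathcal K$ be the set of $\rho\in C^2(\Delta,A)$ such that $c-d\rho$ is inflated from $\Delta'$, taken modulo coboundaries and inflated cochains.

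### 3.1. Linear cocycles

Let $\mathrm{Fil}^p$ consist of the cochains which depend on their last $p$ arguments only modulo $M$. This filtration gives the Hochschild–Serre spectral sequence. Restricting the first $q$ arguments to $M$ identifies $E_1^{p,q}$ with $C^p(\Delta',H^q(M,A))$ [HS, Ch. II]. Since $A$ is divisible, $H^2(M,A)$ is the group of alternating forms.

Call $c$ *linear* if $c\in\mathrm{Fil}^2$. In that case put $\langle m,\varepsilon(\delta,\delta')\rangle=c(m,\delta,\delta')$. The cocycle identities at $(\delta_1,m,\delta_2,\delta_3)$ and $(m,\delta_1,\delta_2,\delta_3)$ show that $\varepsilon\in Z^2(\Delta',M^*)$ and
$$c(m\delta_1,\delta_2,\delta_3)=c(\delta_1,\delta_2,\delta_3)+\langle m,\delta_1\varepsilon(\delta_2,\delta_3)\rangle.\tag{3.1}$$
If $c$ is not cohomologous to a linear cocycle, then $\mathcal K=\emptyset$.

Choose $x_0:Q\to M$ with $x_0(1)=0$ and $x_0(m\delta)=m+x_0(\delta)$. An invariant alternating form $\lambda$ is an element of $E_2^{0,2}$. It is therefore represented by a cochain $\rho_\lambda\in C^2(\Delta,A)$ with $d\rho_\lambda\in\mathrm{Fil}^2$. We take $\rho_0=0$.

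**Lemma 3.1.** *Let $c$ be linear, and let $\varepsilon_\lambda$ be the $2$-cocycle attached to $c-d\rho_\lambda$. Then the cochains $\rho_\lambda-x_0\cup y$ form a set of representatives for $\mathcal K$. Here $\lambda$ runs over invariant alternating forms, and $y\in C^1(\Delta',M^*)$ runs over solutions of $dy=\varepsilon_\lambda$ modulo coboundaries.*

*Proof.* Both $dx_0$ and $c-d\rho_\lambda-x_0\cup\varepsilon_\lambda$ are inflated. Hence $\rho_\lambda-x_0\cup y$ lies in $\mathcal K$ exactly when $dy=\varepsilon_\lambda$.

Let $\rho\in\mathcal K$. Then $d\rho\in\mathrm{Fil}^2$, so $\rho|_M$ defines an invariant form $\lambda$. Up to a coboundary, $\rho'=\rho-\rho_\lambda$ lies in $\mathrm{Fil}^1$. The identity $d\rho'(\delta_1,m,\delta_2)=0$ shows that $\rho'+x_0\cup y$ is inflated, where $\langle m,y(\delta)\rangle=-\rho'(m,\delta)$.

If $x_0\cup y-df$ is inflated, compare its values at $(m,\delta)$ and $(\delta,m^\delta)$. This shows that $y$ is the coboundary of $-f|_M\in M^*$. Conversely, $x_0\cup d\phi\equiv dx_0\cup\phi$ for $\phi\in M^*$. ∎

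### 3.2. Non-linear cocycles

Put $\Theta_j=M^j\rtimes\Delta$, with coordinate cocycles $x_1,\dots,x_j$. For $I\subset\{1,\dots,j\}$ there is a homomorphism $\pi_I:\Theta_j\to\Delta$ sending $((m_a),\delta)$ to $(\sum_{a\in I}m_a)\delta$. Define
$$D^jc=\sum_I(-1)^{j-|I|}\pi_I^*c.$$

Call a cochain on $\Theta_j$ *reduced* if it vanishes on each subgroup $x_a=0$. The cocycle $D^jc$ is reduced. The reduced cochains are the image of the projector $\prod_a(1-p_a^*)$, where $p_a$ kills the $a$th coordinate.

By the Künneth formula, the reduced part of $H^q(M^j,A)$ vanishes for $q<j$ and consists of the $j$-linear forms for $q=j$. Hence the reduced part of $H^q(\Theta_j,A)$ vanishes for $q<j$. For $q=j$ it is identified with the invariant $j$-linear forms, via the cup product $x_1\cup\dots\cup x_j$.

For a cochain $\omega$ on $\Theta_2$, we write $\omega(x,x')$ for its pull-back along the map with coordinates $x,x'$.

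**Lemma 3.2.** *Suppose $c$ is not cohomologous to a linear cocycle. Then one of the following holds.*

1. *For $j=2$ or $j=3$ we have $D^jc=x_1\cup\varepsilon+d\omega$. Here $\varepsilon\in Z^2(\Theta_{j-1},M^*)$, in the coordinates $x_2,\dots,x_j$, is not a coboundary. Both $\varepsilon$ and $\omega$ vanish on each subgroup $x_a=0$ with $a\ge2$. If $j=3$, then $\varepsilon$ is a cup product of $x_2$ and $x_3$. If $j=2$, then $\varepsilon$ is symmetric on $M\times M\subset\Theta_1$.*
2. *We have $D^2c=d\omega$ with $\omega$ reduced, and*
$$\omega(x_1,x_2)+\omega(x_1+x_2,x_3)\equiv\omega(x_2,x_3)+\omega(x_1,x_2+x_3),\tag{3.2}$$
$$\omega(x_1,x_2)-\omega(x_2,x_1)\equiv\beta(x_1\cup x_2).\tag{3.3}$$
*Here $\beta$ is an invariant bilinear form which is not $\lambda+\lambda^t$ for any invariant $\lambda$.*

*Proof.* Let $\mathrm{alt}\,c$ be the signed sum of $c|_M$ over the six permutations of its arguments. This is the trilinear form attached to $D^3c$. If it is non-zero, then (1) holds with $j=3$. Suppose it is zero.

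Consider $D^2c$ on $\Theta_2=M\rtimes\Theta_1$. It vanishes on $M$, so it gives a class in $H^1(\Theta_1,H^2(M,A))$. This class vanishes on $\Delta$, because $D^2c$ is reduced. On the other factor $M$ it is given by $\mathrm{alt}\,c=0$. So the class is zero and $D^2c$ has a linear representative.

As $D^2c$ vanishes on $\Theta_1$, formula (3.1) gives $D^2c=x_1\cup\varepsilon+d\omega$. Applying $1-p_2^*$ gives the required vanishing. The antisymmetrisation of $\varepsilon$ on $M\times M$ is computed by $\mathrm{alt}\,D^2c$, which is zero. Thus (1) holds unless $D^2c$ is a coboundary.

Now let $D^2c=d\omega$ with $\omega$ reduced. The description of reduced cohomology gives (3.2) and (3.3). Suppose $\beta=\lambda+\lambda^t$ with $\lambda$ invariant. Subtracting $\lambda(x_1\cup x_2)$ from $\omega$, we may assume $\beta=0$. We show that $c$ then has a linear representative.

For $a=(g,0)$ and $a'=(0,g')$ in $M^2$, put $\nu(g,g')=\omega(a,a')-\omega(a',a)$. Then $\nu+\nu^t=\beta=0$.

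Since $D^2c\equiv0$, the pull-back of $[c|_M]$ is additive in homomorphisms to $M$. So $[c|_M]$ vanishes if it vanishes on all cyclic subgroups. For odd $\ell$ it does, because $-1$ acts trivially on $H^3(\mathbb Z/\ell,A)$. For $\ell=2$, take $g'=g$ and compute
$$c(g,g,g)=d\omega(a,a,a')-d\omega(a,a',a)+d\omega(a',a,a)=2\nu(g,g)=0.$$

We may therefore assume $c\in\mathrm{Fil}^1$. This changes $\omega$ by a cochain symmetric in $x_1,x_2$, so still $\beta=0$. Now $\omega|_{M^2}$ is a cocycle, so $\nu$ is bilinear. For $\delta\in\Delta$, antisymmetrise
$$d\omega(a,a',\delta)-d\omega(a,\delta,a'^\delta)+d\omega(\delta,a^\delta,a'^\delta)$$
in $a,a'$. The result is
$$(\delta\nu-\nu)(g,g')=c(g,g',\delta)-c(g',g,\delta).$$
The right side represents the image of $c$ in $H^1(\Delta',H^2(M,A))$. The identity also shows that the additive map $g\mapsto\nu(g,g)\in A[2]$ is invariant.

If this map is non-zero, then $M=\mathbb Z/2$ and $H^2(M,A)=0$. Otherwise $\nu$ is alternating. In both cases the image of $c$ vanishes, so $c$ has a linear representative. ∎

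## 4. Counting with local conditions

### 4.1. Statement of the result

For each $v$ let $\Lambda_v\subset\mathrm{Hom}(\Gamma_v,G)$ be stable under conjugation. For almost all $v$, assume that $\Lambda_v$ is the set of those $\xi$ for which every element of $\mathcal A$ is a local norm.

Let $z_1,\dots,z_n\in Z^3(G,\mathbb Z)$. Unless they are all zero, assume two things for every $v$ and every $\xi\in\Lambda_v$. First, $\mathcal A$ consists of local norms for $\xi$. Second, each $z_j$ restricts to a coboundary $dz_{j,D}$ on $D=\mathrm{Im}\,\xi$. We fix the $z_{j,D}$, taking them to be zero if all $z_j$ are zero.

For $\kappa\in C^2(G\times\Gamma_k,A)$ and $\xi\in\Lambda_v$ put
$$c_\kappa=\sum_j\alpha_j\cup z_j-d\kappa,\qquad t_\kappa(\xi)=\xi^*\Big(\sum_j\alpha_j\cup z_{j,\mathrm{Im}\,\xi}-\kappa\Big).$$
Then $t_\kappa(\xi)$ is a framing of $\xi^*c_\kappa$. For $a\in G$, formula (2.3) gives
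$$t_\kappa(\xi^a)\equiv t_\kappa(\xi)+\xi^*h_ac_\kappa,\tag{4.1}$$
because a local norm has trivial cup product with $\xi^*H^2(D,\mathbb Z)$.

For a $G$-extension with $\varphi_v\in\Lambda_v$ for all $v$, put $\theta(\varphi)=\mathrm{CS}(\varphi^*c_0,(t_0(\varphi_v)))$.

Let $\mathcal B_z$ be the set, modulo coboundaries, of those $\kappa$ with $c_\kappa=0$ and $\kappa|_{\Gamma_k}=0$ such that $\mathrm{inv}_v\,t_\kappa(\xi)=0$ for all $\xi\in\Lambda_v$ and almost all $v$.

**Theorem 4.1.** *The set $\mathcal B_z$ is finite. Along any admissible sequence,*
$$\sum_{\substack{\varphi:\ H_C(\varphi)\le X_C\ \forall C\\ \varphi_v\in\Lambda_v\ \forall v}}e(\theta(\varphi))=\Big(\frac{|G|}{|\mathrm{Hom}(G,k^*)|}\sum_{\kappa\in\mathcal B_z}\mathfrak c(\kappa)+o(1)\Big)\mathcal M,$$
*where $\varphi$ runs over $G$-extensions and*
$$\mathfrak c(\kappa)=\frac{(\mathrm{Res}_{s=1}\zeta_k)^\varpi}{\prod_C\Gamma(\varpi_C)}\prod_v\frac1{\zeta_{k,v}(1)^\varpi|G|}\sum_{\xi\in\Lambda_v}\frac{e(\mathrm{inv}_v\,t_\kappa(\xi))}{H_v(\xi)}.$$

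The proof occupies the rest of this section. Passing to subsequences, we assume that $Y_i=X_{C_i}$ for a fixed type $C_i\subset G_{i-1}\smallsetminus G_i$. Below, $S\supset S_0$ is always a finite set outside which $\Lambda_v$ is the norm condition and $\mathcal A$ consists of units.

### 4.2. Partial solutions

Let $\mathcal X_i$ be the set of pairs $(\psi,\xi)$ of the following kind. The map $\psi$ is a $Q_i$-extension. The family $\xi\in\prod_v\Lambda_v$ satisfies $H_C(\xi)\le X_C$ for all $C$, and each $\xi_v$ lifts $\psi|_{\Gamma_v}$.

Give each local lift the mass $|G_i|^{-1}$. For $v\notin S$, the unramified lifts of an unramified $\psi|_{\Gamma_v}$ have total mass $1$. We thus obtain a finite measure on $\mathcal X_i$.

Say that $\kappa$ has *level $i$* if $c_\kappa$ is inflated from $Q_i\times\Gamma_k$. In that case put
$$\theta_\kappa(\psi,\xi)=\mathrm{CS}(\psi^*c_\kappa,(t_\kappa(\xi_v))),\qquad N_i(\kappa)=\int_{\mathcal X_i}e(\theta_\kappa).$$
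Outside a finite set of places depending only on $\kappa$, the framing $t_\kappa(\xi_v)$ is unramified whenever $\xi_v$ is. The quantity $N_i(\kappa)$ is unchanged if we add to $\kappa$ a coboundary or a cochain on $Q_i\times\Gamma_k$. The sum in Theorem 4.1 is $N_r(0)$.

### 4.3. An upper bound

**Proposition 4.2.** *For $v\notin S$, let $\Lambda_v'\subset\Lambda_v$ be stable under conjugation and contain the unramified homomorphisms. Put $a_{v,C}=|G|^{-1}\#\{\xi\in\Lambda_v'\text{ of type }C\}$. Then, uniformly in the $\Lambda_v'$, the part of $\mathcal X_i$ where $\xi_v\in\Lambda_v'$ for all $v\notin S$ has mass*
$$\ll\prod_C\frac{X_C}{\log X_C}\exp\Big(\sum_{v\notin S,\ q_v\le X_C}\frac{a_{v,C}}{q_v}\Big).$$

*Proof.* We adapt the method of Erdős and Shiu [Shi]. Let $T$ be a finite set of primes outside $S$, each labelled with a type. Let $\mathfrak n_C$ be the product of those labelled $C$; we always assume $N\mathfrak n_C\le X_C$. Put
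$$R_j(T)=\sum_\psi\prod_{v\in T}\frac{\#\{\xi\in\Lambda_v'\text{ of the given type lifting }\psi|_{\Gamma_v}\}}{|G_j|},$$
where $\psi$ runs over $Q_j$-extensions unramified outside $S\cup T$. The mass to be bounded is $\ll\sum_TR_i(T)$, and $R_0(T)$ is the product of the corresponding $a_{v,C}$. Repeated use of Lemma 2.2 gives
$$R_j(T)\ll(2^{|T|}h_j)^{O(1)}.\tag{4.2}$$

Write $Y=Y_j$. Let $Y^{1/2}\le B\le Y$, and let $u\ge4$ satisfy $P:=Y^{1/u}\ge(\log X_*)^{4/\delta_0}$. Let $\mathfrak b$ run over products of distinct primes outside $S\cup T$ of norm greater than $P$, all labelled $C_j$. We claim that, for a constant $K$,
$$\sum_{N\mathfrak b\le B}R_j(T\cup\mathfrak b)\ll K^u\Big(\frac{B}{\log Y}R_{j-1}(T)+(2^{|T|}h_j)^{O(1)}B^{1-\delta_0/2}\Big).\tag{4.3}$$

There are at most $u$ primes in $\mathfrak b$. Bound each of their factors by a constant times the indicator of ramification. Majorise the condition $N\mathfrak b\le B$ by $\exp(1-N\mathfrak b/B)$. Fix the induced $Q_{j-1}$-extension. Its lifts, if there are any, form a torsor under $Z^1(\Gamma_k,M_j)$, and we apply Lemma 2.3.

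Only classes $y$ unramified outside $S\cup T$ contribute. The term of $y$ depends on $\mathfrak b$ through $\prod_{v\mid\mathfrak b}f_y(v)$, where
$$f_y(v)=\sum_{0\ne g\in M_j,\ \sigma_vg=q_vg}e([g,y(\sigma_v)]).$$
By (2.1), the class $y=0$ gives the first term of (4.3).

If $y\ne0$, then $f_y$ is a class function of mean zero by Lemma 2.2(1). By Theorem 2.1 and partial summation, $\sum_{q_v>P}f_y(v)q_v^{-s}$ converges and is $o(|s|)$ for $\mathrm{Re}\,s\ge1-\delta_0/2$. The corresponding Euler product is therefore $O(\exp|s|)$ there. Mellin inversion against $\Gamma(s)B^s$ bounds the sum over $\mathfrak b$ by $O(B^{1-\delta_0/2})$. With Lemma 2.2(2), this proves (4.3).

Now list the primes of $\mathfrak n_{C_j}$ by increasing norm. Write $\mathfrak n_{C_j}=\mathfrak m\mathfrak b$, where $\mathfrak m$ is the longest initial segment of norm at most $Y^{1/2}$. Let $u\ge4$ be least such that all primes of $\mathfrak b$ have norm greater than $Y^{1/u}$. If $u>4$, then
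$$N\mathfrak m>Y^{1/4},\quad\text{and all primes of }\mathfrak m\text{ have norm at most }Y^{1/(u-1)}.\tag{4.4}$$

Let $p_j(\mathfrak m)$ be the sum of $K^u$ over $u=4$ and all $u>4$ satisfying (4.4). Apply Rankin's trick with exponent $K'(u-1)/\log Y$, where $K'$ is a large constant. For $f$ as in (2.1) this gives
$$\sum_{N\mathfrak m\le Y}\frac{f(\mathfrak m)p_j(\mathfrak m)}{N\mathfrak m}\ll\exp\Big(\sum_{q_v\le Y}\frac{f(v)}{q_v}\Big).\tag{4.5}$$

For $0\le j\le i$ put
$$U_j=\sum_TR_j(T)\prod_{j<l\le i}\frac{Y_l\,p_l(\mathfrak n_{C_l})}{N\mathfrak n_{C_l}\log Y_l}.$$
Apply (4.3) with $B=Y/N\mathfrak m$. When $Y^{1/u}<(\log X_*)^{4/\delta_0}$, use (4.2) instead. In that case all primes of $\mathfrak m$ have norm $(\log Y)^{O(1)}$, and Rankin's trick saves a fixed power of $Y$.

Since $h_j\log X_*=Y^{o(1)}$, we obtain $U_j\ll U_{j-1}+Y_j^{-\eta}\prod_CX_C$ for some $\eta>0$. Finally, (2.1) and (4.5) give the required bound for $U_0$. ∎

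### 4.4. Three special primes

Fix $i\ge1$ and $\kappa$ of level $i$. We use the notation of §3 with $Q=Q_i$, $M=M_i$ and $c=c_\kappa$. Write $C=C_i$ and $Y=Y_i$.

**Proposition 4.3.** *Every finite subset of $\mathcal K$ lies in a finite subset $\mathcal K'$ for which*
$$N_i(\kappa)=\frac{|M|}{|H^0(\Delta',M^*)|}\sum_{\rho\in\mathcal K'}N_{i-1}(\kappa+\rho)+o(\mathcal M).$$

We prove this in §§4.4–4.6. If $c$ has a linear representative, we change $\kappa$ so that $c$ is linear.

Choose a finite Galois extension $F/k$ containing $\mu_{|G|^2}$ and $\sqrt[|G|]{\mathcal A}$. Take it so large that $\kappa$ and the cochains $\rho_\lambda,\varepsilon,\omega$ factor through $\mathrm{Gal}(F/k)$ in their Galois arguments. We require that those with values in $A$ take values in $F^{*|G|}$. We also require that each $\rho_\lambda|_M$ is cohomologous over $F^*$ to a bilinear cocycle. Enlarge $S$ so that $F/k$ is unramified outside $S$ and all these values are $S$-units.

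In the linear case, let $\mathcal K'$ consist of the elements in Lemma 3.1 for which $y$ factors through $Q_{i-1}\times\mathrm{Gal}(F/k)$. These sets exhaust $\mathcal K$ as $F$ grows. In the non-linear case $\mathcal K'=\emptyset$.

Call $\xi_v$ *special* if $v\notin S$ splits completely in $F$, and $\xi_v(\tau_v)\in C$, and $\xi_v(\sigma_v)\in\langle\xi_v(\tau_v)\rangle$. Fix a small $\eta>0$ and put $I_a=(Y^{\eta^{a+1}},Y^{\eta^a}]$ for $a=1,2,3$. Call $\xi$ *rich* if every type occurs outside $S$ and each $I_a$ contains the norm of a place where $\xi$ is special.

By Proposition 4.2 and Chebotarev's theorem, the non-rich parts of $\mathcal X_i$ and $\mathcal X_{i-1}$ have mass $\ll(\eta^{\delta_1}+o(1))\mathcal M$. Here $\delta_1>0$ and the implied constant are independent of $\eta$. It therefore suffices to compare the rich parts for fixed $\eta$.

For rich $\xi$, let $v_a$ be the first special place with norm in $I_a$. The *background* of $(\psi,\xi)$ consists of:

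- the induced $Q_{i-1}$-extension $\psi'$;
- the set $T$ of ramified places of $\xi$ outside $S\cup\{v_1,v_2,v_3\}$;
- the conjugacy classes of the $\xi_v$ for $v\in S\cup T$.

Fix a background, and let $L$ be the compositum of $F$ and the field of $\psi'$. As every type occurs outside $S$, we have $\mathrm{Gal}(L/k)=Q_{i-1}\times\mathrm{Gal}(F/k)$. So for forms on $M$, invariance under $\Gamma_k$ is the same as invariance under $\Delta'$. Any lift of $\psi'$ ramified at $v_1$ is surjective.

Enlarge $S\cup T$ to a separating set $\Sigma$ by Lemma 2.2; then $\log N\Sigma\ll(\log X_*)^2$. The places $v_a$ run over primes split completely in $L$, with norms in subintervals of the $I_a$, apart from $O(\log X_*)$ exceptions. They are subject to $q_{v_1}q_{v_2}q_{v_3}\le B$, where $B$ is $Y$ divided by the contribution of the background to $H_C$.

Call a quantity *negligible* if it is
$$\ll(2^{|T|}h_i\log X_*)^{O(1)}BY^{-\eta'}$$
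for some $\eta'>0$ depending on $\eta$. By Lemma 2.2 and admissibility, negligible errors sum to $o(\mathcal M)$ over all backgrounds. In particular we may ignore the exceptional primes and assume that $v_a\notin\Sigma$.

### 4.5. Cancellation

Fix non-zero $g_1,g_2,g_3\in M$. Let $\mathfrak q_a$ run over the primes of $L$ above completely split places $v\notin\Sigma$ with $q_v\in I_a$. For each, choose a decomposition group belonging to $\mathfrak q_a$, taking $\Gamma_v$ when it belongs to $\mathfrak q_a$. Choose also a standard cocycle $x_a=x_{\mathfrak q_a}$ with value $g_a$ on the generator of tame inertia. We write $x_{a'}(\mathfrak q_a)$ for the value at Frobenius.

Consider the lifts of $\psi'$ with inertia $g_a$ at $\mathfrak q_a$ and no other ramification outside $\Sigma$. They are the maps
$$\psi=(x_1+x_2+x_3)s_0,$$
where $s_0$ is one of at most $(2^{|T|+1}h_i)^{O(1)}$ lifts unramified outside $\Sigma$.

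Say that $\Phi(\mathfrak q_1,\mathfrak q_2,\mathfrak q_3)$ *oscillates* if
$$Z=\sum_{N\mathfrak q_1N\mathfrak q_2N\mathfrak q_3\le B}f_1(\mathfrak q_1)f_2(\mathfrak q_2)f_3(\mathfrak q_3)\,\Phi$$
is negligible, uniformly for $|f_a|\le1$. The $f_a$ can in particular select the one prime above each $v$ to which $\Gamma_v$ belongs.

To prove oscillation we may restrict each $\mathfrak q_a$ to a *cell*. On a cell, $N\mathfrak q_a\in(P_a,2P_a]$ and the cocycles $x_a|_{\Gamma_w}$, $w\in\Sigma$, are constant. We may assume $P_1P_2P_3\le B$.

**Lemma 4.4.** *Let $\phi_1,\phi_2,\phi_3\in M^*$ and let $\beta$ be an invariant bilinear form. Then*
$$e\Big([x_1(\mathfrak q_2),\beta(\cdot,g_2)]+\sum_{a\ne a'}[x_{a'}(\mathfrak q_a),\phi_a]\Big)$$
*oscillates unless there is an invariant bilinear form $\lambda$ with*
$$\beta=\lambda+\lambda^t,\quad\phi_1=-\lambda(g_1,\cdot),\quad\phi_2=-\lambda(g_2,\cdot),\quad\phi_3=\lambda(\cdot,g_3).$$

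*Proof.* Take $a<a'$ and fix the third variable. The remaining two interact through a factor
$$e([x_{a'}(\mathfrak q_a),\phi]+[x_a(\mathfrak q_{a'}),\phi']).$$
Apply Cauchy–Schwarz to remove the coefficient of $\mathfrak q_a$, duplicating $\mathfrak q_{a'}$ as $\mathfrak r,\mathfrak r'$. Pairs above the same place are negligible.

For the other pairs put $x=x_{\mathfrak r}-x_{\mathfrak r'}$. By (2.2) and Lemma 2.4, the summand is the value at $\mathfrak q_a$ of the character $e([x,\phi]+[g_a,y'])$ of $\Gamma_L$. Here $y'$ takes the value $\phi'$ on the inertia generator at $\mathfrak r$. The norm of $\mathfrak q_a$ runs over an interval. So Theorem 2.1 saves a power of $P_a$ unless the character is trivial.

If it is trivial, the submodule $(x,y')(\Gamma_L)\subset M\oplus M^*$ surjects onto $M$ and does not contain $M^*$. It is therefore the graph of a map $m\mapsto\lambda_{aa'}(\cdot,m)$, with $\lambda_{aa'}$ invariant. This forces
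$$\phi=-\lambda_{aa'}(g_a,\cdot),\qquad\phi'=\lambda_{aa'}(\cdot,g_{a'}).$$

Suppose such forms exist for all three pairs. Comparing the expressions for $\phi_1$ and for $\phi_3$ gives $\lambda_{12}=\lambda_{13}=\lambda_{23}=:\lambda$. Then $\phi_2=-\lambda(g_2,\cdot)$ and $\phi_2+\beta(\cdot,g_2)=\lambda(\cdot,g_2)$, whence $\beta=\lambda+\lambda^t$. ∎

Now fix $s_0$, the $\xi_w$ for $w\in\Sigma$, and the values of each $\xi_{v_a}$ on inertia and Frobenius. Let $g_a$ be the image of $\xi_{v_a}(\tau_{v_a})$. At $\Sigma$, the condition that $\xi$ lifts $\psi$ is constant on products of cells. At $v_a$ it has the form
$$\sum_{a'\ne a}x_{a'}(\mathfrak q_a)=m_a(\mathfrak q_a)\tag{4.6}$$
for some function $m_a$. Let $\Phi$ be $e(\theta_\kappa)$ when these conditions hold, and zero otherwise. The next two lemmas prove Proposition 4.3 in the non-linear case.

**Lemma 4.5.** *In case (1) of Lemma 3.2, the function $\Phi$ oscillates.*

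*Proof.* We first extend $\theta_\kappa$ to all triples. At each $w\in\Sigma$ and each $\mathfrak q_a$, choose a framing for every local homomorphism to $Q$, extending the given choice. At other places use unramified framings.

Fix the six values $x_{a'}(\mathfrak q_a)$. The conditions (4.6) can then be absorbed into the $f_a$.

If $j=2$, fix $\mathfrak q_3$ and apply Cauchy–Schwarz once, duplicating $\mathfrak q_2$. If $j=3$, apply it twice, duplicating $\mathfrak q_2$ and then $\mathfrak q_3$. This removes $f_1$ and the cell conditions on $x_1$. We keep the cell conditions on the other variables and the prescribed values $x_2(\mathfrak q_3)$ and $x_3(\mathfrak q_2)$. By positivity we may sum over the prescribed values of $x_a(\mathfrak q_1)$ for $2\le a\le j$. This leaves only the conditions
$$x_a(\mathfrak q_1)=x_a'(\mathfrak q_1)\qquad(2\le a\le j),\tag{4.7}$$
where a dash denotes the duplicate. Diagonal terms are negligible, so we assume that all the primes lie over different places.

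Let $\Sigma_1$ consist of $\Sigma$ and the places below the primes other than $\mathfrak q_1$. Let $\vartheta$ be the alternating sum of $\theta_\kappa$ over the duplicated variables. It remains to save a power of $P_1$ in the sum of $e(\vartheta)$ over those $\mathfrak q_1$ in an interval which satisfy (4.7). The sum may carry bounded weights depending on $x_1|_{\Gamma_w}$ for $w\in\Sigma_1\smallsetminus\Sigma$.

Define $s':\Gamma_k\to\Theta_{j-1}$ by
$$s'=(x_2-x_2';\,(x_2'+x_3)s_0)\quad\text{or}\quad s'=(x_2-x_2',\,x_3-x_3';\,(x_2'+x_3')s_0),$$
according as $j=2$ or $3$. Subtract from $\vartheta$ the same expression with $x_1=0$, which is independent of $\mathfrak q_1$. The difference is a Chern–Simons invariant of $(x_1,s')^*D^jc$.

The class of $s'^*\varepsilon$ vanishes at every $w\in\Sigma_1$. Indeed, some $x_a-x_a'$ vanishes on $\Gamma_w$, except when $j=2$ and $w$ lies below $\mathfrak q_2$ or $\mathfrak q_2'$. In that case $\varepsilon|_{M\times M}$ defines an abelian extension of exponent dividing $\ell^2$. The local homomorphism lifts to this extension because $\mu_{\ell^2}\subset k_w$. Since $\Sigma_1$ is separating, Poitou–Tate duality gives $y\in C^1(\Gamma_{\Sigma_1},M^*)$ with $dy=s'^*\varepsilon$.

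Use the global primitive $(x_1,s')^*\omega-x_1\cup y$. At $\Sigma$ and at $\mathfrak q_1$, the framings cancel in pairs and $\omega$ pulls back to zero. Hence
$$\vartheta=\text{constant}+[g_1,y(\sigma_{\mathfrak q_1})]+\sum_{w\in\Sigma}\mathrm{inv}_w(x_1\cup y)+\sum_{w\in\Sigma_1\smallsetminus\Sigma}\vartheta_w(x_1|_{\Gamma_w})$$
for some functions $\vartheta_w$. Expand the factors at $\Sigma_1\smallsetminus\Sigma$ in characters and apply Lemma 2.4. We are left with $O(1)$ sums of $e([g_1,\tilde y(\sigma_{\mathfrak q_1})])$, subject to (4.7), where $\tilde y\in C^1(\Gamma_{\Sigma_1},M^*)$ and $d\tilde y=s'^*\varepsilon$.

The inertia groups at the duplicated primes show that $s'$ surjects onto the finite group $\Theta_{j-1}/\Gamma_F$. Let $K$ be the field it cuts out. On $\Gamma_K$, the cochain $\tilde y$ is an equivariant homomorphism. It is non-zero, since otherwise $\varepsilon$ would be a coboundary, and so it is surjective. Our summand therefore has mean zero on every coset of $\Gamma_K$ in $\Gamma_L$.

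It is also a class function on $\Gamma_L$. Indeed, if $\sigma$ satisfies (4.7) and $\gamma\in\Gamma_L$, then
$$\tilde y(\sigma)-\tilde y(\sigma^\gamma)=\varepsilon(s'\sigma,s'\gamma)-\varepsilon(s'\gamma,s'\sigma)=0$$
by the last two assertions of Lemma 3.2(1). Theorem 2.1 gives the required saving. ∎

**Lemma 4.6.** *In case (2) of Lemma 3.2, the function $\Phi$ oscillates.*

*Proof.* Write $c(x)=(xs_0)^*c$, and pull back $\omega$ using $s_0$. Then
$$c(x_1+x_2+x_3)=\sum_ac(x_a)-2c(0)+d\big(\omega(x_1,x_2)+\omega(x_1+x_2,x_3)\big).$$
Choose framings $t_v^{(a)}$ of $c(x_a)$ depending only on $\mathfrak q_a$. Take them unramified outside $\Sigma\cup\{v_a\}$, and constant on cells at $\Sigma$. Choose framings $t_v^{(0)}$ of $c(0)$, unramified outside $\Sigma$. Up to a sum of functions of one variable, $\theta_\kappa$ equals
$$\sum_v\mathrm{inv}_v\Big(t_\kappa(\xi_v)-\sum_at_v^{(a)}+2t_v^{(0)}-\omega(x_1,x_2)-\omega(x_1+x_2,x_3)\Big).\tag{4.8}$$
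The terms at $\Sigma$ are constant on products of cells. Those outside $\Sigma\cup\{v_1,v_2,v_3\}$ vanish.

At $v=v_3$, the cochain $t_v^{(1)}+t_v^{(2)}-t_v^{(0)}+\omega(x_1,x_2)$ is an unramified framing of $c(x_1+x_2)$. So this term depends only on $\mathfrak q_3$ and $(x_1+x_2)(\mathfrak q_3)$. By (4.6) it depends only on $\mathfrak q_3$. By (3.2), the term at $v_1$ likewise depends only on $\mathfrak q_1$.

At $v_2$ we first exchange $x_1$ and $x_2$ using (3.3). The term there is a function of $\mathfrak q_2$ plus
$$-\mathrm{inv}_{v_2}\beta(x_1\cup x_2)=[x_1(\mathfrak q_2),\beta(\cdot,g_2)].$$
Detect (4.6) with characters of $M$ and apply Lemma 4.4. Every term oscillates, since $\beta$ is not of the form $\lambda+\lambda^t$. ∎

### 4.6. The linear case

Let $c$ be linear and put $\kappa_\lambda=\kappa+\rho_\lambda$. If $v\notin S$ splits completely in $L$, then $\psi^*c_{\kappa_\lambda}$ vanishes identically on $\Gamma_v$ for every lift $\psi$ of $\psi'$. So $0$ is a framing at $v$.

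For special $\xi_v$ we have
$$t_{\kappa_\lambda}(\xi_v)\equiv0,\tag{4.9}$$
because this cocycle comes from a cyclic group and has values in $F^{*|G|}$.

Let $\theta_\lambda^\flat$ be $\theta_{\kappa_\lambda}$ with the framings at $v_1,v_2,v_3$ replaced by $0$. It does not involve the $\xi_{v_a}$, and $\theta_\kappa=\theta_0^\flat$ by (4.9). Replacing $\rho_\lambda|_M$ by a bilinear cocycle and using (2.2), we find
$$\theta_\lambda^\flat=\theta_0^\flat+\sum_a\mathrm{inv}_{v_a}\psi^*\rho_\lambda=\theta_0^\flat+\sum_a[\psi(\sigma_{v_a}),\lambda(g_a,\cdot)].\tag{4.10}$$

Let $n_C$ be the order of the elements of $C$. Let $\tilde g\in C$ have image $g=\psi(\tau_v)$. The special lifts of $\psi|_{\Gamma_v}$ with inertia $\tilde g$ have total mass
$$\frac{n_C}{|G_{i-1}|}\sum_{\phi\in M^*,\ \langle g,\phi\rangle=0}e([\psi(\sigma_v),\phi]).$$
Insert this at $v_1,v_2,v_3$.

By (3.1) we have $D^2c=0$. Apply (4.8) with $\omega=0$ and with zero framings at the completely split places outside $\Sigma$. It shows that, on products of cells, $\theta_0^\flat$ is a sum of functions of one variable.

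By Lemma 4.4 with $\beta=0$, all terms are negligible except those with $\phi_a=\lambda(g_a,\cdot)$ for one invariant skew form $\lambda$. Since $\lambda(g_1,g_1)=0$ and the conjugates of $g_1$ span $M$, this form is alternating. By (4.10), the contribution of our background to $N_i(\kappa)$ is, up to a negligible error,
$$\sum_\lambda\Big(\frac{n_C}{|G_{i-1}|}\Big)^3\sum_{v_1,v_2,v_3}\ \sum_{\tilde g_1,\tilde g_2,\tilde g_3\in C}\ \sum_\psi\int e(\theta_\lambda^\flat).\tag{4.11}$$
Here $\psi$ has inertia $g_a$ and arbitrary Frobenius at $v_a$. The integral is over the $\xi_v$ at the other places.

Fix $\lambda$. Suppose first that $\psi'^*\varepsilon_\lambda$ is not a coboundary. By Lemma 2.2 it is non-trivial at some $v$, necessarily in $S\cup T$. Local duality gives $m\in H^0(k_v,M)$ with $\mathrm{inv}_v(m\cup\varepsilon_\lambda)\ne0$. For $a\in G_{i-1}$ with image $m$, formula (4.1) reads
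$$t_{\kappa_\lambda}(\xi_v^a)\equiv t_{\kappa_\lambda}(\xi_v)+m\cup\psi'^*\varepsilon_\lambda.\tag{4.12}$$
Conjugation by $a$ permutes the allowed lifts of $\psi|_{\Gamma_v}$, so the term of $\lambda$ in (4.11) vanishes. This $\lambda$ contributes nothing to $\mathcal K'$ either.

Otherwise choose $y$ with $dy=\psi'^*\varepsilon_\lambda$. Since $\psi'$ lifts everywhere locally, it has a global lift $s_0$ by Lemma 2.2. Choose $t^\circ$ with $dt^\circ=s_0^*c_{\kappa_\lambda}$. By (3.1), the cochain $t^\circ-x\cup y$ is a primitive of $(xs_0)^*c_{\kappa_\lambda}$.

The summand for $\psi=xs_0$ is thus a product of local functions of $x$. Formula (4.12) holds for every $m\in M$, and shows that these functions depend only on cohomology classes. Apply Lemma 2.3. The dual sum runs over all solutions of $dy=\psi'^*\varepsilon_\lambda$ modulo coboundaries, and the term of $\lambda$ in (4.11) becomes
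$$\frac{|M|}{|H^0(\Delta',M^*)|}\sum_yP(y)\sum_{v_1,v_2,v_3}\prod_{a=1}^3\Big(\frac{n_C}{|G_{i-1}|}\sum_{\tilde g\in C}e([g,y(\sigma_{v_a})])\Big),\tag{4.13}$$
where
$$P(y)=\prod_v\frac1{|G_{i-1}|}\sum_{\xi_v}e\big(\mathrm{inv}_v(t_{\kappa_\lambda}(\xi_v)-t^\circ+x_v\cup y)\big).$$
In this product, $\xi_v$ runs over the lifts of $\psi'|_{\Gamma_v}$ that lie in the prescribed class if $v\in S\cup T$ and are unramified otherwise. Its image in $Q$ is $x_vs_0$.

We have $P(y)\ll O(1)^{|T|}$, and $P(y)=0$ unless $y$ is unramified outside $S\cup T$. The number of such $y$ is bounded by Lemma 2.2(2). If $y|_{\Gamma_L}\ne0$, then it is surjective. The sum over $\tilde g$ is then a class function of mean zero on $\Gamma_L$, invariant under $\Gamma_k$. Theorem 2.1, applied to the sum over $v_1$, shows that these $y$ are negligible.

The remaining $y$ factor through $Q_{i-1}\times\mathrm{Gal}(F/k)$. As $\lambda$ varies, they correspond to the elements $\rho=\rho_\lambda-x_0\cup y$ of $\mathcal K'$. A primitive of $\psi'^*c_{\kappa+\rho}$ is $t'=t^\circ+s_0^*(x_0\cup y)$, and
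$$t_{\kappa+\rho}(\xi_v)-t'=t_{\kappa_\lambda}(\xi_v)-t^\circ+x_v\cup y.$$
By (4.9), special and unramified $\xi_{v_a}$ give the same local invariant. The special ones have total mass $n_C|C|/|G_{i-1}|$. So the term of $y$ in the sum in (4.13) is exactly the contribution of our background to $N_{i-1}(\kappa+\rho)$. This proves Proposition 4.3. ∎

### 4.7. The leading constant

Let $\kappa$ have level $0$. Subtracting its restriction to $\Gamma_k$, we may assume that $\kappa|_{\Gamma_k}=0$ and $c_\kappa=0$. Extend $\mathfrak c(\kappa)$ by zero outside $\mathcal B_z$.

**Lemma 4.7.** *We have $N_0(\kappa)=(\mathfrak c(\kappa)+o(1))\mathcal M$, and $\mathcal B_z$ is finite.*

*Proof.* For each $D$, the class of $\sum_j\alpha_j\cup z_{j,D}-\kappa$ on $D\times\Gamma_k$ comes from an extension of a finite quotient by some $\mu_N$. For almost all $v$, its invariant at $\xi$ is found by lifting the relation $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{q_v}$ to this extension. Thus $\mathrm{inv}_v\,t_\kappa(\xi)$ depends only on $\xi(\tau_v)$, $\xi(\sigma_v)$ and the image of $\sigma_v$ in a fixed finite quotient of $\Gamma_k$. The same is true of the condition $\xi\in\Lambda_v$.

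The function
$$f_C(v)=\frac1{|G|}\sum_{\xi\in\Lambda_v\text{ of type }C}e(\mathrm{inv}_v\,t_\kappa(\xi))$$
is independent of the choice of $\Gamma_v$, so it is frobenian in the sense of [FLN, §2]. The real part of its mean is at most $\varpi_C$. Equality holds for all $C$ exactly when $\kappa\in\mathcal B_z$.

For large $S$, the multiple Dirichlet series attached to $N_0(\kappa)$ is the product of $\prod_C\prod_{v\notin S}(1+f_C(v)q_v^{-s_C})$ and a series converging absolutely for $\mathrm{Re}\,s_C>1/2$. Apply [FLN, Prop. 2.3] and the Selberg–Delange theorem [Ten, Thm. II.5.2] to each factor. Convolution and dominated convergence give the asymptotic formula.

Two elements of $\mathcal B_z$ differ by a class in $H^2(G\times\Gamma_k,A)$ which vanishes on $\Gamma_k$, and on $\Lambda_v$ for almost all $v$. Its restriction to $G$ lies in a finite group. If that restriction is zero, the class comes from some $y\in H^1(k,\mathrm{Hom}(G,A))$.

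Put $F_0=k(\mu_{|G|},\sqrt[|G|]{\mathcal A})$. At almost all places split in $F_0$, every inertia element is allowed, so $y$ vanishes there. Hence $y$ lies in the finite group $H^1(F_0/k,\mathrm{Hom}(G,A))$. ∎

For $\kappa$ of level $i$, let $\mathcal T_i(\kappa)$ be the set of $\rho\in C^2(Q_i\times\Gamma_k,A)$ for which $\kappa+\rho$ has level $0$, modulo coboundaries and cochains on $\Gamma_k$. We prove by induction that
$$N_i(\kappa)=\Big(\frac{|Q_i|}{|\mathrm{Hom}(Q_i,k^*)|}\sum_{\rho\in\mathcal T_i(\kappa)}\mathfrak c(\kappa+\rho)+o(1)\Big)\mathcal M.\tag{4.14}$$
Inflation in degree $2$ has finite kernel, so only finitely many terms are non-zero. The case $i=0$ is Lemma 4.7.

For $i\ge1$, choose $\mathcal K'$ to contain the images of the non-zero terms. Apply Proposition 4.3 and the induction hypothesis. The addition map
$$\coprod_{\rho\in\mathcal K}\mathcal T_{i-1}(\kappa+\rho)\longrightarrow\mathcal T_i(\kappa)$$
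is surjective. Its fibres are torsors under the kernel of the last map in the exact sequence
$$0\to\mathrm{Hom}(Q_{i-1},k^*)\to\mathrm{Hom}(Q_i,k^*)\to H^0(\Delta',M^*)\to H^2(\Delta',A)\to H^2(\Delta,A).$$
This kernel has order $|H^0(\Delta',M^*)|\,|\mathrm{Hom}(Q_{i-1},k^*)|/|\mathrm{Hom}(Q_i,k^*)|$. Multiplying the constants gives (4.14). The case $i=r$, $\kappa=0$ is Theorem 4.1. ∎

## 5. Proof of results

### 5.1. Proof of Theorem 1.2

Apply Theorem 4.1 with $\mathcal A=1$ and $z=0$, so that $\mathcal B_z=\mathcal B$. By orthogonality of characters,
$$\sum_{\kappa\in\mathcal B}\mathfrak c(\kappa)=|\mathcal B|\,\tau\Big(\mathrm{BM}\cap\prod_v\Lambda_v\Big).$$
The set $\mathrm{BM}$ is defined by conditions at finitely many places and contains the trivial family. It therefore has positive measure. ∎

### 5.2. Proof of Corollary 1.3

The conjecture gives $h_i=X_*^{o(1)}$, so the sequences in question are admissible. Theorem 1.2 therefore holds uniformly for $B^\eta\le X_C\le2B$.

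Cover the region by boxes whose endpoints have ratio $1+\eta'$ in each coordinate. Apply inclusion–exclusion in each box, and let $\eta'\to0$ after $B\to\infty$. The count is asymptotic to $\mathfrak c_{k,G}$ times the volume of $\{\prod_Cx_C\le B,\ x_C\ge B^\eta\}$, which gives the formula. ∎

### 5.3. Proof of Theorem 1.6

As in §5.1, Theorem 4.1 with $z=0$ gives $N_{\rm loc}\sim\mathfrak c_{\rm loc}\mathcal M$ with $\mathfrak c_{\rm loc}>0$. It also shows that a positive proportion of these extensions split completely at any given finite set of places.

By Tate's theorem, $(k^*\cap N\mathbf A_K^*)/NK^*$ is dual to the group $\mathcal Z$ of classes in $H^3(G,\mathbb Z)$ which vanish on all decomposition groups.

Let $g\ne1$ and $h$ be commuting elements of $G$. At almost all places split in $F_0$, the homomorphism $(\tau_v,\sigma_v)\mapsto(g,h)$ satisfies the norm condition. Apply Proposition 4.2 with its conjugates removed from $\Lambda_v$. We find that only $o(\mathcal M)$ extensions have no decomposition group conjugate to $\langle g,h\rangle$. Thus $\mathcal Z\subset B_0(G)$ for 100% of the extensions.

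The decomposition groups outside $S_0$ are metacyclic, so they have trivial Bogomolov multiplier [Bog]. Hence $B_0(G)$ vanishes on them, which proves the first assertion. The second follows by considering the extensions split at $S_0$. ∎

### 5.4. Proof of Theorem 1.5

**Lemma 5.1.** *Let $K/k$ be a $G$-extension from which $\alpha\in k^*$ is everywhere locally a norm. Then $\alpha$ is a global norm if and only if $\mathrm{CS}(\alpha\cup z,(\alpha\cup z_{D_v}))=0$ for all $[z]\in\mathcal Z$. Here $D_v$ is the decomposition group at $v$, and $dz_{D_v}=z|_{D_v}$.*

*Proof.* Put $\mathsf N=\sum_{g\in G}g$. The norm one torus has character group $\mathbb Z[G]/\mathbb Z\mathsf N$. We compute its perfect Poitou–Tate pairing by the cochain formula of [Mil, Ch. I, §4].

Choose $\beta\in\mathrm{Hom}(\mathbb Z[G],A)$ with $\beta(\mathsf N)=\alpha$, and $\Gamma_v$-invariant elements $\beta_v$ with the same property. Then $d\beta$ represents the class of $\alpha$, and it is locally the coboundary of $\beta-\beta_v$.

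Choose $\tilde z\in C^2(G,\mathbb Z[G])$ with $d\tilde z=z\mathsf N$, and $t$ with $dt=\alpha\cup z$. Then $d\beta\cup\tilde z=d(\beta\cup\tilde z-t)$. The pairing is therefore $\sum_v\mathrm{inv}_v(t-\beta_v\cup\tilde z)$. Since $H^2(D_v,\mathbb Z[G])=0$, we have $\beta_v\cup\tilde z\equiv\alpha\cup z_{D_v}$. ∎

Partition the extensions counted by $N_{\rm loc}$ according to their conjugacy classes at $S_0$. By Theorem 1.6, on each part the group $\mathcal Z$ is constant outside a set of size $o(\mathcal M)$. By Lemma 5.1, the indicator of $\mathcal A\subset NK^*$ is the average of $e(\theta(\varphi))$ over $(z_1,\dots,z_n)\in\mathcal Z^n$. Theorem 4.1 now gives $N_{\rm glob}=(\mathfrak c_{\rm glob}+o(1))\mathcal M$.

For positivity, restrict to extensions split completely at a large finite set $S$, so that $\mathcal Z=B_0(G)$. The finite sets $\mathcal B_z$ do not depend on $S$. We may therefore take $S$ so large that all their local invariants vanish outside $S$. At $v\in S$ we have $t_\kappa(\xi)=0$ for the trivial $\xi$. So every $\mathfrak c(\kappa)$ that occurs is positive, and the term $z=0$, $\kappa=0$ does occur. Hence $\mathfrak c_{\rm glob}>0$.

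Finally, assume the independence hypothesis. Since $k^*/\mu(k)$ is free, $\sum_j[z_j]\otimes\alpha_j\ne0$ in $H^3(G,\mathbb Z)\otimes k^*$ whenever some $[z_j]\ne0$. By the Künneth formula, this group injects into $H^3(G\times\Gamma_k,A)$. So $c_0$ is not a coboundary and $\mathcal B_z$ is empty. Only the zero tuple contributes to the average over $B_0(G)^n$, which gives the proportion $|B_0(G)|^{-n}$. ∎
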